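\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\length}{length}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Gbb}{\mathbb{G}}
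\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}

\title[Continuous cohomology in equal characteristic]{Continuous cohomology of compact Chevalley groups in equal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected Chevalley group, with $p\geq 5$ in type $G_2$, and let $K$ be a compact open subgroup of $G(\Fbb_q((t)))$, where $q$ is a power of $p$. We determine the continuous finite-dimensional representations of $K$ over local fields of characteristic $p$, and we identify their continuous cohomology, in all degrees, with the cohomology of an explicit affine group scheme. This is a counterpart of Lazard's comparison theorem for $p$-adic Lie groups. The role of the Lie algebra is played by a product of perfected arc groups, with one factor for each Frobenius orbit of continuous embeddings of $\Fbb_q((t))$ into the field of coefficients.
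\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\subsection{Background}
Let $K$ be a compact $p$-adic Lie group with Lie algebra $\gfrak$. Every continuous finite-dimensional representation $V$ of $K$ over $\Qbb_p$ can be differentiated, and Lazard proved in \cite[V.2.4]{Laz65} that $H^*_{\cont}(K,V)\cong H^*(\gfrak,V)^K$. In particular,
\begin{equation}\label{eq:Lazard}
\varinjlim_{K'\subset K\text{ open}}H^*_{\cont}(K',V)\cong H^*(\gfrak,V).
\end{equation}
This theorem is the basic means of computing with continuous cohomology in $p$-adic arithmetic. It has integral and locally analytic refinements \cite{HKN11,Tam15}, which again concern groups over fields of characteristic $0$.

Now let $F=\Fbb_q((t))$, and let $K$ be a compact open subgroup of a semisimple group $G(F)$. There are three obstacles to a similar theory. First, $K$ may contain infinite elementary abelian $p$-groups, so nothing like Lazard's finite resolution exists. Second, $F$ has uncountably many continuous embeddings into a given local field, and an algebraic representation can be twisted by any of them. Third, continuous cocycles need not be analytic. The standard example is
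\[
K\to \gfrak(F),\qquad \gamma\mapsto \frac{d\gamma}{dt}\gamma^{-1}.
\]
It is not a coboundary on any open subgroup, although $H^1(\gfrak,\gfrak)=0$ for large $p$. Thus \eqref{eq:Lazard} is false as it stands.

\begin{question}\label{question}
Is there an algebraic object which controls the continuous representations of $K$ over local fields of characteristic $p$, and whose cohomology computes their continuous cohomology?
\end{question}

The closest earlier results are the following. On the side of representations, Borel and Tits described abstract homomorphisms between isotropic simple groups, and they pointed out that derivations give homomorphisms with non-reductive image \cite{BT73}. Pink classified the Zariski dense compact subgroups of semisimple groups over arbitrary local fields \cite{Pin98}. His theorem governs the irreducible representations of $K$, but not their extensions. On the side of cohomology, Cline, Parshall, Scott and van der Kallen computed $H^i(G(\Fbb_q),V)$, for $q$ large in terms of $i$ and $V$, as the \emph{generic cohomology} $\varinjlim_r H^i(G,V^{(r)})$ \cite{CPSK77}. This is the cohomology of the perfection of $G$ \cite{CW22}. Djament and Touz\'e proved an analogue for classical groups of large rank over infinite perfect fields \cite{DT21}. We know of no published comparison theorem for the continuous cohomology of the groups $K$ above.

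In this paper we answer Question \ref{question} for split simply connected groups.

\subsection{Statements of the main results}
Let $G$ be a split, simply connected, almost simple group. \emph{If $G$ is of type $G_2$, we assume $p\geq 5$.} Let $C$ be an algebraic closure of a local field containing $\Fbb_q$, and put $\mfrak=\{x\in C\mid |x|<1\}$.

\subsubsection*{The substitute for the Lie algebra}
Let $J$ be the arc group of $G$, given by $J(B)=G(B[[t]])$, and let $J^{\perf}=\varprojlim_{\Fr}J$ be its perfection. For $x\in\mfrak\setminus\{0\}$, the Taylor expansion $a(t)\mapsto a(x+t)$ is a ring homomorphism $F\to C[[t]]$. It gives
\[
\tau_x\colon G(F)\to J(C)=J^{\perf}(C).
\]
Choose a set $\Xi$ of representatives for the orbits of the bijection $x\mapsto x^q$ on $\mfrak\setminus\{0\}$, and put
\[
\Gbb=\prod_{x\in\Xi}J^{\perf}_C.
\]
We regard a compact open subgroup $K\subset G(F)$ as a pro-constant group scheme over $C$. There is a homomorphism
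\[
\delta\colon K\to (K\times\Gbb)(C),\qquad \gamma\mapsto(\gamma,(\tau_x(\gamma))_{x\in\Xi}).
\]

\begin{theorem}[Theorems \ref{thm:comparison} and \ref{thm:representations}]\label{thm:main}
Let $K\subset G(F)$ be a compact open subgroup.
\begin{enumerate}
\item Pullback along $\delta$ is an equivalence from the category of finite-dimensional algebraic representations of $K\times\Gbb$ to the category of continuous finite-dimensional representations of $K$ over $C$.
\item For every such representation $V$ and every $i\geq0$, the map
\[
\delta^*\colon H^i(K\times\Gbb,V)\to H^i_{\cont}(K,V)
\]
is an isomorphism of finite-dimensional vector spaces.
\end{enumerate}
\end{theorem}

\subsubsection*{Consequences}
By (1), every continuous representation carries a canonical action of $\Gbb$. For an algebraic representation $V$ of $G_C$, we write $V(x)$ for the representation of $G(F)$ obtained from the embedding $t\mapsto x$.

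\begin{corollary}\label{cor:main}
\begin{enumerate}
\item For every continuous finite-dimensional representation $V$ of $K$ over $C$,
\[
\varinjlim_{K'\subset K\text{ open}}H^*_{\cont}(K',V)\cong H^*(\Gbb,V).
\]
\item Let $V_1,\dots,V_m$ be algebraic representations of $G_C$ of finite dimension, and let $x_1,\dots,x_m\in\Xi$ be distinct. Then
\[
H^*_{\cont}\Bigl(K,\bigotimes_j V_j(x_j)\Bigr)\cong H^*(K,\Fbb_p)\otimes_{\Fbb_p}\bigotimes_j H^*(J^{\perf}_C,V_j).
\]
\item The factor $H^*(J^{\perf}_C,V_j)$ contains the generic cohomology of $V_j$ as a direct summand. It vanishes if the centre of $G(C)$ acts on $V_j$ by a nontrivial character.
\end{enumerate}
\end{corollary}

For example, if $n$ is not a power of $p$, then $H^*_{\cont}(K,F^n)=0$ for every compact open subgroup $K\subset SL_n(F)$, including those with trivial centre.

\begin{remark}
We do not treat non-split groups. The condition in type $G_2$ is used only to quote a dimension formula from \cite{BMM15}.
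\end{remark}

\subsubsection*{Method}
Let $K_0=G(\Fbb_q[[t]])$, and let $R$ be the ring of integers of a local field in $C$. We construct a flat affine group scheme $\Kcal$ over $R$ with special fibre $K_0$ and geometric generic fibre $K_0\times\Gbb$. The continuous cochains of $K_0$ are the completion of the algebraic cochains of $\Kcal$. Therefore the comparison follows once the cohomology of $\Kcal$ is known to be finitely generated over $R$.

The group $\Kcal$ is the group of Frobenius fixed points in a large arc group $P$. The Lang map expresses its cohomology as the cohomology of $P$ with coefficients in $\Ocal(P)$. We filter $\Ocal(P)$ by dominant weights, and only finitely many weights contribute in each degree. This step follows the method of Bendel, Nakano and Pillen for finite Chevalley groups \cite{BNP14}. In our situation, however, each graded piece has infinite rank. We compute its contribution from a coherent complex on an algebraic space of divisors over $R$. A divisor in the support of this complex is stable under $x\mapsto x^q$ away from a fixed finite set. This forces the support to be finite over $R$.

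\subsection{Outline of the paper}
Section 1 constructs Weyl modules in families. Section 2 proves a Peter--Weyl theorem for $J$ in characteristic $p$ and derives vanishing and coherence theorems from it. Section 3 introduces $\Kcal$ and proves the finite generation of its cohomology. Section 4 deduces the results stated above.

\subsection{Convention}
\begin{itemize}
\item For a flat affine group scheme $H$ over a noetherian ring, an \emph{$H$-module} is an $\Ocal(H)$-comodule. Finite generation, flatness and length refer to the base ring. Every $H$-module is the union of its finitely generated submodules.
\item $R\Gamma(H,M)$ is the Hochschild complex $M\otimes\Ocal(H)^{\otimes\bullet}$. It commutes with base change and with filtered colimits in $M$ and $\Ocal(H)$. Over a field it satisfies the K\"unneth formula. See \cite[I.4, I.6]{Jan03}.
\item A \emph{coefficient field} is a finite extension $E\subset C$ of the local field used to define $C$. Continuous representations and continuous cochains over $C$ are understood to be defined over some coefficient field.
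\end{itemize}

\subsection{Notation}
We regard $G$ as a pinned group over $\Zbb$, with Borel subgroup $TN$, root subgroups $u_\alpha$, simple coroots $\alpha_i^\vee$ and fundamental weights $\omega_i$. We put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. We write $\leq$ for the dominance order and $\hgt$ for the linear form which is $1$ on the simple roots. Let $\gamma\mapsto\gamma^{\tp}$ be the anti-involution which is the identity on $T$ and exchanges opposite root subgroups. The usual dual of a module $M$ is $M^*$. The same dual with the action $(\gamma\xi)(v)=\xi(\gamma^{\tp}v)$ is $M^\vee$; it has the same weights as $M$. The letter $\kappa$ denotes an algebraically closed field.

\section{Preliminaries on arc groups}
In this section and the next, $k$ is any field, of characteristic different from $2$ and $3$ in type $G_2$.

\subsection{Arc groups along a divisor}
We use the arc groups of Beilinson and Drinfeld \cite{BD04}. Let $B$ be a noetherian ring and $g\in B[t]$ a monic polynomial. For a smooth affine group $H$ over $\Zbb$, define $B$-groups
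\[
H\{g\}\colon B'\mapsto H(B'[t]/(g)),\qquad H[[g]]=\varprojlim_n H\{g^n\}.
\]
Thus $J=G[[t]]$. The group $H\{g\}$ is smooth. If $g\mid g'$, then $H\{g'\}\to H\{g\}$ is smooth and surjective, as one sees on geometric fibres. If $g$ divides a power of $g'$, there is a natural map $H[[g']]\to H[[g]]$. Over $\kappa$ we have
\[
G[[g]]=\prod_{g(x)=0}G[[t-x]],
\]
and we identify each factor with $J$ by the coordinate $t-x$. Weights are always taken with respect to the constant torus $T\subset G[[g]]$.

On a $G[[g]]$-module $M$, write $u_\alpha(ct^r)=\sum_m c^m e^{(m)}_{\alpha,r}$. The \emph{root operator} $e^{(m)}_{\alpha,r}$ shifts weights by $m\alpha$. For a $B$-submodule $Q\subset M$, let $\langle Q\rangle$ be the sum of the images of $Q$ under all products of root operators.

\begin{lemma}\label{lem:generation}
The module $\langle Q\rangle$ is the smallest $G[[g]]$-submodule containing $Q$. In particular, the property that $Q$ generates $M$ is stable under base change.
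\end{lemma}
\begin{proof}
We may assume that $M$ is finitely generated, so that the action factors through some $G\{g^n\}$. We have to show that the coaction $\langle Q\rangle\to(M/\langle Q\rangle)\otimes\Ocal(G\{g^n\})$ is zero. This can be checked over each local ring $B'$ of $\Ocal(G\{g^n\})$. The ring $B'[t]/(g^n)$ is semilocal and $G$ is simply connected. Hence $G(B'[t]/(g^n))$ is generated by root elements \cite{AS76}, and these preserve the image of $\langle Q\rangle\otimes B'$.
\end{proof}

\begin{lemma}\label{lem:fibres}
Let $H$ be a flat affine $B$-group. Let $\Phi$ be an exact $B$-linear functor from $H$-modules to complexes of $B$-modules which commutes with filtered colimits. Suppose that $\Phi(M)$ is acyclic whenever $M$ is a vector space over the residue field of a prime of $B$. Then $\Phi(M)$ is acyclic for all $M$.
\end{lemma}
\begin{proof}
Otherwise, let $\mathfrak a$ be maximal among the ideals which annihilate some $M$ with $H^*\Phi(M)\neq0$. For $b\notin\mathfrak a$, the kernel and the cokernel of $b$ on $M$ are killed by a larger ideal. So $b$ acts bijectively on $H^*\Phi(M)$. It follows that $\mathfrak a$ is prime and that $H^*\Phi(M)=H^*\Phi(M_{\mathfrak a})=0$, a contradiction.
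\end{proof}

\subsection{Weyl modules in families}
Let $\Ucal_{\Zbb}$ be Garland's integral form of the enveloping algebra of $\gfrak[t]$. It is generated by the divided powers $e^{(m)}_{\alpha,r}$, the distributions on $T$, and the coefficients $\Lambda_{i,r}$ of $\alpha_i^\vee(1-ct)=\sum_r\Lambda_{i,r}c^r$. For $\lambda$ dominant, the \emph{local Weyl module} of $\Ucal_{\Zbb}\otimes\kappa$ is generated by a vector $w$ of weight $\lambda$, with the relations
\[
e^{(m)}_{\alpha,r}w=0\ \ (m>0),\qquad \Lambda_{i,r}w=0\ \ (r>0),\qquad e^{(m)}_{-\alpha,0}w=0\ \ (m>\langle\lambda,\alpha^\vee\rangle)
\]
for all $\alpha>0$ and all $i$.

\begin{theorem}[{\cite[Corollary 1.5.3]{BMM15}, \cite[Corollary A]{Nao12}}]\label{thm:dimension}
The local Weyl module has a finite dimension $d_\lambda$ which does not depend on $\kappa$ (with characteristics $2,3$ excluded in type $G_2$). Moreover, $d_{\lambda+\mu}=d_\lambda d_\mu$.
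\end{theorem}

The local Weyl module over $\Qbb$ is graded, so it integrates to a $J$-module. By Lemma \ref{lem:generation}, $\langle\Zbb w\rangle$ is a graded $J_{\Zbb}$-stable lattice in it. We write $\Delta(\lambda)$ for the base change of this lattice to any field, and put $\nabla(\lambda)=\Delta(\lambda)^\vee$. Their weights are $\leq\lambda$, and $\lambda$ has multiplicity one. From now on, $B$ and $\kappa$ are $k$-algebras.

A \emph{configuration} is a finitely supported family $z=(z_x)_{x\in\kappa}$ of dominant weights. We put $|z|=\sum_x z_x$. If $z$ is supported on the roots of $g$, we have $G[[g]]$-modules $\Delta(z)=\boxtimes_x\Delta(z_x)$ and $\nabla(z)=\boxtimes_x\nabla(z_x)$. A \emph{highest vector of type $z$} is a vector fixed by $N[[g]]$ on which $s\in T[[g]]$ acts by $\prod_x z_x(s(x))$.

\begin{lemma}\label{lem:local Weyl}
A $G[[g]]$-module over $\kappa$ which is generated by a highest vector $v$ of type $z$ is a quotient of $\Delta(z)$. In particular, its dimension is at most $d_{|z|}$.
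\end{lemma}
\begin{proof}
Suppose first that $g=t$. The generators of $\Ucal_{\Zbb}$ define integral distributions on each $G\{t^n\}$, so $\Ucal_{\Zbb}$ acts on the module. The vector $v$ satisfies the relations above, the last one by the theory of $SL_2$. Hence the dimension is at most $d_{|z|}$. For general $g$, the same bound follows by applying the factors $G[[t-x]]$ one after another.

Now consider the submodule generated by $(w,v)$ in the direct sum of $\Delta(z)$ and the given module. It surjects onto $\Delta(z)$, and by the bound this surjection is an isomorphism.
\end{proof}

Let $A=A(\lambda)$ be the polynomial $k$-algebra on the coefficients $a_1,\dots,a_\ell$ of universal monic polynomials $f_i$ of degree $\lambda_i$. Here $\ell=\sum_i\lambda_i$. We grade $A$ by giving the roots of the $f_i$ degree one. Its $\kappa$-points are the configurations $z$ with $|z|=\lambda$, through $f_i=\prod_x(t-x)^{\langle z_x,\alpha_i^\vee\rangle}$. Put $f=\prod_i f_i$, and define a character of $T[[f]]$ over $A$ by
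\[
\chi(s)=\prod_i\Nm_{(A[t]/(f_i))/A}(\omega_i(s)).
\]
The next proposition constructs the global Weyl module of \cite{CP01}. In characteristic $0$, its realization inside a tensor product is well known; see \cite{Kat18}.

\begin{proposition}\label{prop:global Weyl}
There is a graded $G[[f]]$-module $W=W(\lambda)$, free of rank $d_\lambda$ over $A$, whose fibre at $z$ is $\Delta(z)$. It is generated by $W_\lambda=Aw$, on which $T[[f]]$ acts by $\chi$.
\end{proposition}
\begin{proof}
Let $\tilde A=k[x_{ij}]$ be the finite extension of $A$ over which $f_i=\prod_j(t-x_{ij})$. Let $G[[f]]$ act on
\[
\tilde W=\tilde A\otimes_k\bigotimes_{i,j}\Delta(\omega_i)
\]
through the maps to $G[[t-x_{ij}]]$. Let $w$ be the product of the highest vectors, and put $W=\langle Aw\rangle$. This is a finitely generated graded $A$-module.

By Lemma \ref{lem:local Weyl}, its fibre at $z$ is a quotient of $\Delta(z)$. At the generic point the $x_{ij}$ are distinct, so $w$ generates the geometric generic fibre of $\tilde W$ over $\tilde A$. This fibre has dimension $\prod_i d_{\omega_i}^{\lambda_i}=d_\lambda$. By semicontinuity, all fibres of $W$ have dimension $d_\lambda$. Hence $W$ is projective, and it is free because it is graded. The equality $W_\lambda=Aw$ can be checked on fibres.
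\end{proof}

\begin{lemma}\label{lem:top}
Let $M$ be a $G[[g]]$-module over $B$ with no weight $>\lambda$.
\begin{enumerate}
\item The group $N[[g]]$ fixes $M_\lambda$. There is a unique $A\otimes_kB$-module structure on $M_\lambda$ such that, over $B[u,g(u)^{-1}]$, the element $\alpha_i^\vee(u-t)$ acts by $f_i(u)$.
\item Suppose that $M$ is finitely generated, and let $B'$ be the image of $A\otimes_k B$ in $\End_B(M_\lambda)$. Then $f$ divides a power of $g$ in $B'[t]$, and $T[[g]]$ acts on $M_\lambda$ by $\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $M$ is finitely generated. The first assertion holds for weight reasons. Let
\[
\begin{pmatrix}u-t&-1\\1&0\end{pmatrix}
\]
act through the $i$-th root $SL_2$, and let $\phi_i(u)\in\End_B(M_\lambda)[u]$ be its block from $M_\lambda$ to $M_\lambda$. After inverting $g(u)$, the element $u-t$ is a unit, and the matrix lies in the big cell with diagonal part $\alpha_i^\vee(u-t)$. So $\phi_i(u)$ is the action of $\alpha_i^\vee(u-t)$. Over $B((u^{-1}))$ this action is $u^{\lambda_i}\alpha_i^\vee(1-t/u)$, and the last factor is congruent to $1$ modulo $u^{-1}$. Hence $\phi_i$ is monic of degree $\lambda_i$. Since $\phi_i(u)$ and $\phi_j(u')$ commute, so do their coefficients. This proves (1).

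The element $f_i(u)$ acts invertibly on a faithful finite module over $B'[u,g(u)^{-1}]$. So it is a unit of this ring, and it divides a power of $g$. The action of $T[[g]]$ agrees with $\chi$ on the constant torus and on the elements $\alpha_i^\vee(u-t)$. Over any $B$-algebra, a unit modulo $g^n$ is represented by a monic polynomial. After a finite free extension, it is therefore a product of units of the form $t-u$. This proves (2).
\end{proof}

By (2), both $W\otimes_AM_\lambda$ and $W^\vee\otimes_AM_\lambda=\Hom_A(W,M_\lambda)$ are $G[[g]]$-modules, the group acting on the first factor.

\begin{proposition}\label{prop:universal}
Let $M$ be as in Lemma \ref{lem:top}.
\begin{enumerate}
\item There is a unique equivariant map $W\otimes_AM_\lambda\to M$ which is the identity on $M_\lambda$.
\item Suppose that $B$ is a field or a discrete valuation ring, and that $M$ is flat. Then there is a unique equivariant map $c_M\colon M\to W^\vee\otimes_AM_\lambda$ which is the identity on $M_\lambda$. It is functorial, and compatible with gradings and with base change. Its kernel is the largest submodule without the weight $\lambda$.
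\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $M$ is finitely generated. We first show that an $A\otimes B$-submodule $Q\subset M_\lambda$ of finite length satisfies
\begin{equation}\label{eq:length}
\length\langle Q\rangle\leq d_\lambda\length Q.
\end{equation}
By filtering $Q$ and extending scalars, we reduce to $B=\kappa$. By filtering again, we reduce to $\dim Q=1$, which is Lemma \ref{lem:local Weyl}.

Let $M'\subset(W\otimes_AM_\lambda)\oplus M$ be generated by the diagonal copy of $M_\lambda$. For a maximal ideal $\mathfrak n\subset B$, the module $M'/\mathfrak n^rM'$ surjects onto $W\otimes_A(M_\lambda/\mathfrak n^rM_\lambda)$. By \eqref{eq:length}, applied to $M'/\mathfrak n^rM'$, this surjection is bijective. Krull's intersection theorem now shows that $M'\to W\otimes_AM_\lambda$ is bijective. So $M'$ is the graph of the map in (1). Uniqueness is clear.

For (2), apply (1) to $M^\vee$ and dualize. For a product $e$ of root operators, $c_M(v)(ew)$ is necessarily the component of weight $\lambda$ of $e^{\tp}v$. The remaining assertions follow from this formula.
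\end{proof}

The results of this subsection hold with the same proofs for $G\times G$, where $W(\lambda,\mu)=W(\lambda)\otimes_kW(\mu)$.

\section{Cohomology of arc groups}
In this section we carry the Peter--Weyl theorem for $J$ over to characteristic $p$, and apply it to cohomology.

\subsection{The Peter--Weyl filtration}
Call a finite set $\pi$ of dominant weights \emph{saturated} if it contains every dominant weight below one of its elements. Ordering the dominant weights by height exhausts them by saturated sets, one weight at a time. A module \emph{has type $\pi$} if its dominant weights lie in $\pi$, or in $\pi\times\pi$ in the case of $G\times G$. We write $X(\pi)$ for the largest submodule of type $\pi$ of a module $X$. By Lemma \ref{lem:generation}, it commutes with field extensions.

Let $J\times J$ act on $X=\Ocal(J)$ by $((\gamma,\gamma')\phi)(y)=\phi(\gamma^{\tp}y\gamma')$, and grade $X$ by loop rotation. Let $I=I(\lambda)$ be the graded dual of $A(\lambda)$, that is, the injective hull of the origin. We use the following consequence of the theorem of Feigin, Khoroshkin and Makedonskyi, which rests on the reciprocity of Chari and Ion \cite{CI15}.

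\begin{theorem}[{\cite[Theorem A]{FKM23}}]\label{thm:FKM}
Over $\Cbb$, there is an isomorphism of graded $G\times G$-modules $X\cong\bigoplus_\lambda(\nabla(\lambda)\boxtimes\nabla(\lambda))\otimes_{\Cbb} I(\lambda)$.
\end{theorem}

\begin{theorem}\label{thm:PW}
Work over $k$. Let $\lambda$ be maximal in a saturated set $\pi$, and put $\pi'=\pi\setminus\{\lambda\}$. The two $A$-module structures on $Q=X(\pi)_{(\lambda,\lambda)}$ agree, and
\[
\epsilon\colon Q\to I,\qquad \phi\mapsto(a\mapsto(a\phi)(1))
\]
is an isomorphism. The map $c_{X(\pi)}$ induces an isomorphism
\[
\gr_\lambda X:=X(\pi)/X(\pi')\cong W^\vee\otimes_AW^\vee\otimes_AI.
\]
\end{theorem}
\begin{proof}
We may assume that $k$ is algebraically closed. A function in $Q$ is fixed by $N[[t]]\times N[[t]]$. Since the big cell is dense, it is determined by its restriction to $T[[t]]$. Hence the two actions of $T[[t]]$ on $Q$ agree, and so do the two $A$-module structures. By Lemma \ref{lem:top} (2), the $a_j$ act locally nilpotently, so $\epsilon$ takes values in $I$. The kernel of $\epsilon$ is stable under $T[[t]]$ and vanishes at $1$. Thus $\epsilon$ is injective.

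Suppose that a submodule of $X$ contains a nonzero function of weight $\lambda$ for one of the two actions. After translating by the other action and projecting to a weight space, we may assume that it is a weight vector for $T\times T$ which does not vanish at $1$. Its weight is then $(\lambda,\lambda)$. Therefore the kernel of $c_{X(\pi)}$ is $X(\pi')$, and we obtain graded injections
\begin{equation}\label{eq:injection}
X(\pi)/X(\pi')\hookrightarrow W^\vee\otimes_AW^\vee\otimes_AI.
\end{equation}
They give an upper bound for the graded dimension of $X(\pi)$. This bound is finite in each degree and independent of $k$. It remains to show that it is attained.

Over $\Cbb$, each graded piece of $X$ is the tensor product of $\Ocal(G)$ with a finite-dimensional module. So it has finite $G\times G$-multiplicities. Summing \eqref{eq:injection} along an exhaustion which passes through $\pi$, and comparing with Theorem \ref{thm:FKM}, we see that the bound is attained. The same then holds over $\Qbb$. Finally, $X_{\Zbb}\cap X_{\Qbb}(\pi)$ is a graded submodule of the free abelian group $X_{\Zbb}$, with torsion-free quotient. Its base change to $k$ embeds in $X_k(\pi)$, so the bound is attained over $k$.
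\end{proof}

\begin{corollary}\label{cor:vanishing}
Over $\kappa$, the following statements hold.
\begin{enumerate}
\item $H^i(J,\kappa)=0$ for $i>0$, and $H^*(J,\nabla(\lambda))=0$ for $\lambda\neq0$.
\item Let $\Sigma\subset\kappa$ be a subset, $H=\prod_{x\in\Sigma}G[[t-x]]$, and $z$ a configuration supported on $\Sigma$. If an $H$-module $Y$ has no weight $\geq|z|$, then $\Ext^*_H(\Delta(z),Y)=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Put $\tilde\nabla(\mu)=W(\mu)^\vee\otimes_{A(\mu)}I(\mu)$. Every nonzero submodule of it has the weight $\mu$. The $\lambda$-weight space of $X$ for the first action is a direct summand of $X$ for the second action, so it is an injective $J$-module. By Theorem \ref{thm:PW}, it contains $\tilde\nabla(\lambda)$, and the quotient has an ascending filtration by modules $\tilde\nabla(\mu)$ with $\mu>\lambda$.

Let $L$ be a finite-dimensional $J$-module. Induction on $i$, for all $\lambda$ at once, shows that $\Ext^i_J(L,\tilde\nabla(\lambda))=0$ for $i>0$ if $L$ has no weight $>\lambda$. The case $L=\kappa$, $\lambda=0$ is the first assertion of (1). The Koszul complex is a finite right resolution of $\nabla(\lambda)$ by sums of copies of $\tilde\nabla(\lambda)$. Hence, if $L$ has no weight $\geq\lambda$, then
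\[
\Ext^*_J(L,\nabla(\lambda))=0\quad\text{and}\quad\Ext^*_J(\Delta(\lambda),L)=\Ext^*_J(L^\vee,\nabla(\lambda))=0.
\]
This gives the rest of (1).

In (2) we may assume that $Y$ is simple, so that $Y=\boxtimes_xL_x$. For some $x$, the module $L_x$ has no weight $\geq z_x$. We conclude by the K\"unneth formula.
\end{proof}

\subsection{Coherence in families}

\begin{proposition}\label{prop:coherence}
Let $M$ be a $G[[g]]$-module over a noetherian $k$-algebra $B$.
\begin{enumerate}
\item If $g$ divides a power of $g'$, then $R\Gamma(G[[g]],M)\to R\Gamma(G[[g']],M)$ is a quasi-isomorphism.
\item If $M$ is finitely generated, then so is $\bigoplus_iH^i(G[[g]],M)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), Lemma \ref{lem:fibres}, applied to the cone, reduces us to $B=\kappa$. Then $G[[g']]=G[[g]]\times J^m$, and we use Corollary \ref{cor:vanishing} (1).

For (2), let $M$ have type $\pi$, and argue by induction on $\pi$. Let $\lambda\in\pi$ be maximal. Proposition \ref{prop:universal} (1) gives maps
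\[
M\leftarrow W\otimes_AM_\lambda\to W^\vee\otimes_AM_\lambda
\]
whose kernels and cokernels have type $\pi\setminus\{\lambda\}$. So it suffices to treat $W^\vee\otimes_AM_\lambda$. If $\lambda=0$, its cohomology is $M_0$ in degree $0$, by (1) applied to the polynomials $1$ and $g$. If $\lambda\neq0$, we claim that its cohomology vanishes. With $B'$ as in Lemma \ref{lem:top}, consider the functor $Q\mapsto R\Gamma(G[[g]],W^\vee\otimes_AQ)$ on $B'$-modules. At a geometric point it gives $R\Gamma(G[[g]],\nabla(z))$ with $z\neq0$, which is acyclic by Corollary \ref{cor:vanishing} (1). The claim follows from Lemma \ref{lem:fibres}.
\end{proof}

\section{An integral model of $K_0\times\Gbb$}
From now on $k=\Fbb_q$ and $K_0=G(k[[t]])$. In this section we fix a coefficient field $E$, with ring of integers $R$ and uniformizer $\varpi$.

\subsection{Frobenius fixed points}

\begin{construction}
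Let $\Dcal\subset R[t]$ be the set of monic polynomials which are congruent to a power of $t$ modulo $\varpi$. Their roots in $C$ are exactly the elements of $\mfrak$. Put
\[
P=\varprojlim_{g\in\Dcal}G\{g\}=\varprojlim_{g\in\Dcal}G[[g]].
\]
This is a flat affine $R$-group, and $P_C=\prod_{x\in\mfrak}G[[t-x]]$. The projection $P\to J_R$ is an isomorphism modulo $\varpi^n$, because $t$ is nilpotent modulo $(g,\varpi^n)$ for every $g\in\Dcal$.

For a $k$-algebra $B'$, consider the ring endomorphism $\sum c_it^i\mapsto\sum c_i^qt^i$ of $B'[t]$. It is natural in $B'$ and sends $g(t^q)$ to $g(t)^q$. So, for a monic $g$ over any $k$-algebra $B$, it defines a homomorphism of $B$-groups
\[
\sigma\colon G\{g(t^q)\}\to G\{g\}.
\]
In the limit we obtain an endomorphism $\sigma$ of $P$ over $R$. On a geometric fibre it maps $G[[t-x]]$ to $G[[t-x^q]]$ by the $q$-Frobenius $\Fr$ of $J$. We define $\Kcal\subset P$ to be the equalizer of $\sigma$ and the identity.
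\end{construction}

Since $R[[t]]/(g)=R[t]/(g)$ for $g\in\Dcal$, the inclusion $k[[t]]\subset R[[t]]$ gives a continuous homomorphism $K_0\to\Kcal(R)$. Modulo $\varpi^n$, the group $\Kcal$ is the fixed point scheme of $\Fr$ on $J$, which is the pro-constant group $K_0$. Over $C$, it is defined by the equations $\gamma_{x^q}=\Fr(\gamma_x)$. The point $x=0$ contributes $K_0$. Every other orbit in $\mfrak$ is infinite and contributes $J^{\perf}$. Thus
\begin{equation}\label{eq:fibres}
\Kcal_{R/\varpi^n}=K_0,\qquad \Kcal_C=K_0\times\Gbb,
\end{equation}
and the map $K_0\to\Kcal(C)$ is $\delta$.

For a $P\times P$-module $Y$, let $Y^\sigma$ be the $P$-module on which $\gamma$ acts as $((\sigma(\gamma)^{-1})^{\tp},\gamma)$. So $\Ocal(P)^\sigma$ has the action $(\gamma\phi)(y)=\phi(\sigma(\gamma)^{-1}y\gamma)$.

\begin{proposition}\label{prop:Lang}
The group $\Kcal$ is flat over $R$. For every $P$-module $M$,
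\[
R\Gamma(\Kcal,M)\simeq R\Gamma(P,M\otimes_R\Ocal(P)^\sigma).
\]
\end{proposition}
\begin{proof}
Consider the Lang map $L\colon P\to P$, $\gamma\mapsto\sigma(\gamma)^{-1}\gamma$. It is the limit of maps $G\{g(t)g(t^q)\}\to G\{g\}$ between smooth $R$-schemes. These are smooth on geometric fibres, because $d\sigma=0$. They are also surjective. Indeed, we must solve $\gamma_x=\Fr(\gamma_{x^{1/q}})y_x$ for finitely many $x$. For $x=0$ this is Lang's theorem. The other points are not periodic, so their equations can be solved recursively.

Hence $L$ is faithfully flat, and so it is a torsor under left translation by $\Kcal=L^{-1}(1)$. In particular $\Kcal$ is flat.

Let $\Kcal\times P$ act on $M\otimes\Ocal(P)$, where $\Kcal$ acts by left translation, and $P$ acts diagonally on $M$ and by right translation. The $P$-cohomology is the $\Kcal$-module $M$, in degree $0$. By faithfully flat descent along $L$, the $\Kcal$-cohomology is the $P$-module $M\otimes\Ocal(P)^\sigma$, in degree $0$. The proposition follows by computing the cohomology of the double complex in the two orders.
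\end{proof}

\subsection{The Peter--Weyl filtration over $R$}
Fix $\lambda$, and put $B=A\otimes_kR=R[a_1,\dots,a_\ell]$. For $g\in\Dcal$, put $B_g=B/(g(a_1),\dots,g(a_\ell))$, which is finite free over $R$. Define the $B$-module
\[
I_R=\varinjlim_{g\in\Dcal}\Hom_R(B_g,R).
\]
It is flat over $R$, and its special fibre is $I(\lambda)$. The module $I_R\otimes_RC$ is the direct sum of the injective hulls of the points $z\in(\Spec A)(C)$ which are supported on $\mfrak$.

\begin{proposition}\label{prop:relative PW}
Let $\lambda$ be maximal in a saturated set $\pi$, and put $\pi'=\pi\setminus\{\lambda\}$. There is an isomorphism of $P\times P$-modules
\[
\gr_\lambda\Ocal(P):=\Ocal(P)(\pi)/\Ocal(P)(\pi')\cong W^\vee\otimes_AW^\vee\otimes_AI_R.
\]
\end{proposition}
\begin{proof}
We begin with the geometric generic fibre. For each dominant $\mu$, choose a subspace $Y_\mu\subset\Ocal(J_C)(\{\nu\leq\mu\})$ which maps isomorphically onto $\gr_\mu\Ocal(J_C)$. In particular $Y_0=C$. By Theorem \ref{thm:PW}, the $Y_\mu$ split the filtration of $\Ocal(J_C)$ by all saturated sets. Hence $\Ocal(P_C)=\bigoplus_z\bigotimes_xY_{z_x}$, where $z$ runs over the configurations supported on $\mfrak$. The sum $Y(\pi)$ of the terms with $|z|\in\pi$ is a submodule of type $\pi$, and
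\[
Z_\lambda:=Y(\pi)/Y(\pi')=\bigoplus_{|z|=\lambda}\bigotimes_x\gr_{z_x}\Ocal(J_C).
\]

The module $Z_\lambda$ has an ascending filtration by modules $\nabla(z)\boxtimes\nabla(z)$. The map $c$ of Proposition \ref{prop:universal} is bijective for these, and its target is an exact functor. So $c$ is bijective for $Z_\lambda$. In particular, every nonzero submodule of $Z_\lambda$ has the weight $(\lambda,\lambda)$. Since $\Ocal(P_C)/Y(\pi)$ is filtered by the $Z_\mu$ with $\mu\notin\pi$, we get $Y(\pi)=\Ocal(P_C)(\pi)$.

The weight space $(Z_\lambda)_{(\lambda,\lambda)}$ is $\bigoplus_z\bigotimes_xI(z_x)$. Both copies of $A$ act on the summand $z$ through the map
\[
\prod_x\Spec A(z_x)_C\to\Spec A_C,\qquad f_i(t)=\prod_xf_{i,x}(t-x).
\]
By Hensel's lemma, this map identifies the completion at the origin with the completion at $z$. Therefore the map $\epsilon$, defined as in Theorem \ref{thm:PW}, identifies this weight space with $I_R\otimes C$.

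We now work over $R$. The two $A$-module structures on $Q=\Ocal(P)(\pi)_{(\lambda,\lambda)}$ agree, since they do over $C$. Every $\phi\in Q$ lies in a $B$-submodule which is finite free over $R$. By Lemma \ref{lem:top} (2), each $a_j$ is topologically nilpotent on it, so its characteristic polynomial lies in $\Dcal$. Thus $\epsilon$ maps $Q$ to $I_R$. Combining $c$ and $\epsilon$, we obtain a map
\[
\gr_\lambda\Ocal(P)\to W^\vee\otimes_AW^\vee\otimes_AI_R.
\]
Both sides are flat, because $\Ocal(P)/\Ocal(P)(\pi')$ is torsion-free. We have shown that the map is bijective over $C$.

The reduction of $\Ocal(P)(\pi)$ modulo $\varpi$ embeds in $\Ocal(J_{R/\varpi})(\pi)$. This embedding is onto, since $\Ocal(P)(\pi)$ contains $\Ocal(J_k)(\pi)\otimes_kR$. The same holds for $\pi'$. So the map is bijective modulo $\varpi$ by Theorem \ref{thm:PW}. A map of flat $R$-modules which is bijective on both fibres is bijective.
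\end{proof}

After twisting, we obtain
\begin{equation}\label{eq:twisted}
(\gr_\lambda\Ocal(P))^\sigma\cong\sigma^*W^*\otimes_AW^\vee\otimes_AI_R.
\end{equation}
Here $\sigma^*W^*$ is the $A$-module $W^*$, with $G[[f(t^q)]]$ acting through $\sigma$.

\subsection{Finite generation}
In this subsection, $M$ is a $P$-module which is finite free over $R$. Its action factors through $G\{g_0\}$ for some $g_0\in\Dcal$.

\begin{proposition}\label{prop:one weight}
For all $\lambda$ and $i$, the $R$-module $H^i(P,M\otimes(\gr_\lambda\Ocal(P))^\sigma)$ is finitely generated.
\end{proposition}
\begin{proof}
Put $h=g_0(t)f(t)f(t^q)\in B[t]$, and
\[
\Mcal=M\otimes_k(\sigma^*W^*\otimes_AW^\vee),\qquad \Fcal=R\Gamma(G[[h]],\Mcal).
\]
The module $\Mcal$ is finite free over $B$. By Proposition \ref{prop:coherence} (2), $\Fcal$ has bounded and finitely generated cohomology over $B$. Its terms are flat and $B$ has finite global dimension, so tensor products with $\Fcal$ are derived tensor products.

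\emph{Step 1: reduction to $\Fcal$.} The element $t$ is topologically nilpotent in the finite free $R$-algebra $B_g[t]/(h)$. So, over $B_g$, the polynomial $h$ divides an element of $\Dcal$. This gives a map $P\to G[[h]]$ over $B_g$, which induces isomorphisms on cohomology by Proposition \ref{prop:coherence} (1). Passing to the colimit over $g$ and using \eqref{eq:twisted}, we obtain
\[
R\Gamma(P,M\otimes(\gr_\lambda\Ocal(P))^\sigma)\simeq\Fcal\otimes^{\mathbb L}_BI_R.
\]

\emph{Step 2: the cohomology of $\Fcal$ is finite over $R$.} Let $B\to\kappa$ be a geometric point of the support of $\Fcal$, so that $\Fcal\otimes_B\kappa$ is not acyclic. Let $z$ be the corresponding configuration, and let $S\subset\kappa$ be its support. Then $\#S\leq\ell$.

We claim that every $x\in S$ satisfies $g_0(x)=0$ or $x^q\in S$. Otherwise, $G[[t-x]]$ acts trivially on $M_\kappa$ and on $\sigma^*W^*_\kappa$. Then $\Mcal_\kappa$ is the external tensor product of $\nabla(z_x)$ with a module for the other factors of $G[[h]]$. Since $z_x\neq0$, its cohomology vanishes by Corollary \ref{cor:vanishing} (1). This is a contradiction.

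Now consider $x,x^q,\dots,x^{q^\ell}$ for $x\in S$. By the claim, either one of these elements is a root of $g_0$, or all of them lie in $S$ and two coincide. Hence $x$ is a root of the monic polynomial
\[
\prod_{0\leq j\leq\ell}g_0(t^{q^j})\prod_{0\leq j<j'\leq\ell}(t^{q^{j'}}-t^{q^j})\in R[t].
\]
So the images of $a_1,\dots,a_\ell$ in $\kappa$ are integral over $R$. Thus $B/\mathfrak p$ is finite over $R$ for every prime $\mathfrak p$ in the support of $\Fcal$, and so is $H^*(\Fcal)$.

\emph{Step 3.} It remains to show that $Q\otimes^{\mathbb L}_BI_R$ has cohomology finite over $R$ whenever the $B$-module $Q$ is finite over $R$. The residue pairing identifies $\Hom_R(R[a]/(g),R)$ with $g^{-1}R[a]/R[a]$. Hence $I_R$ has the flat resolution
\[
\bigotimes_{j=1}^{\ell}\bigl[B\to B[g(a_j)^{-1}\mid g\in\Dcal]\bigr].
\]
The image of $B$ in $\End_R(Q)$ is a finite product of local rings which are finite over $R$. In a factor where $a_j$ is a unit, all $g(a_j)$ are units. In any other factor, some $g(a_j)$ is zero, by the Cayley--Hamilton theorem. So each of these localizations of $Q$ is a direct summand of $Q$. Therefore $Q\otimes^{\mathbb L}_BI_R$ is represented by a bounded complex of finite $R$-modules.
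\end{proof}

\begin{proposition}\label{prop:large weights}
For fixed $i$, we have $H^i(P,M\otimes(\gr_\lambda\Ocal(P))^\sigma)=0$ for all but finitely many $\lambda$.
\end{proposition}
\begin{proof}
The Hochschild complex is flat over $R$. So it suffices to prove vanishing in degrees $\leq i$ on the two geometric fibres. On such a fibre, $P_\kappa=\prod_{x\in\Sigma}G[[t-x]]$ with $\Sigma=\{0\}$ or $\Sigma=\mfrak$. By \eqref{eq:twisted}, it is enough to show that
\[
\Ext^j_{P_\kappa}(\sigma^*\Delta(z),M_\kappa\otimes\nabla(z))=0
\]
for $j\leq i$ and all $z$ supported on $\Sigma$ with $|z|=\lambda$, once $\hgt\lambda$ is large.

The endomorphism $\sigma$ of $P_\kappa$ is faithfully flat. Its kernel $P_1$ is the $q$-Frobenius kernel. Define $P_\kappa$-modules $Y^b$ by $\sigma^*Y^b=H^b(P_1,M_\kappa\otimes\nabla(z))$. The Hochschild--Serre spectral sequence for the groups above has
\[
E_2^{a,b}=\Ext^a_{P_\kappa}(\Delta(z),Y^b).
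\]
If $E_2^{a,b}\neq0$, then $Y^b$ has a weight $\mu\geq\lambda$ by Corollary \ref{cor:vanishing} (2). Then $q\mu$ is a weight of $H^b(P_1,M_\kappa\otimes\nabla(z))$.

We bound these weights. The group $P_1$ is a limit of Frobenius kernels $H_1$ of groups $H=G\{g\}$ over $\kappa$. Filter $\Ocal(H_1)$ by the powers of its augmentation ideal. The associated graded Hopf algebra is $\Ocal(\boldsymbol\alpha_q^n)=\kappa[y_1,\dots,y_n]/(y_1^q,\dots,y_n^q)$, where the weight of each $y_m$ is a root or zero. So, as a $T$-module, $H^b(H_1,M_\kappa\otimes\nabla(z))$ is a subquotient of
\[
M_\kappa\otimes\nabla(z)\otimes H^b(\boldsymbol\alpha_q^n,\kappa).
\]
The $b$-cochains of $\boldsymbol\alpha_q$ have polynomial degree at most $b(q-1)$. By the K\"unneth formula, the same bound holds for $H^b(\boldsymbol\alpha_q^n,\kappa)$, whatever $n$ is. Let $\eta$ be the largest height of a root, and $\eta_M$ the largest height of a weight of $M$. We obtain
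\[
q\hgt\lambda\leq q\hgt\mu\leq\eta_M+\hgt\lambda+b(q-1)\eta.
\]
For $b\leq i$ this bounds $\hgt\lambda$.
\end{proof}

\begin{theorem}\label{thm:finite generation}
For every $i$, the $R$-module $H^i(\Kcal,M)$ is finitely generated.
\end{theorem}
\begin{proof}
Choose a saturated set $\pi$ containing the exceptions in Proposition \ref{prop:large weights}. Then $M\otimes(\Ocal(P)/\Ocal(P)(\pi))^\sigma$ has no cohomology in degree $i$. By Proposition \ref{prop:Lang}, $H^i(\Kcal,M)$ is a quotient of $H^i(P,M\otimes\Ocal(P)(\pi)^\sigma)$. The latter is finitely generated by Proposition \ref{prop:one weight}.
\end{proof}

\section{The comparison theorems}
In this section, $K\subset G(F)$ is a compact open subgroup, and all representations are finite-dimensional.

\subsection{Cohomology}

\begin{theorem}\label{thm:comparison}
For every $K\times\Gbb$-module $V$ and every $i$, the map $\delta^*\colon H^i(K\times\Gbb,V)\to H^i_{\cont}(K,V)$ is an isomorphism of finite-dimensional spaces.
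\end{theorem}
\begin{proof}
Suppose first that $K=K_0$ and that $V$ is the restriction of a $P_C$-module. After enlarging $E$, this module is defined over $E$. A finitely generated $P$-submodule containing a basis is a lattice $M$. Consider the evaluation map
\[
R\Gamma(\Kcal,M)\to C_{\cont}(K_0^\bullet,M).
\]
By \eqref{eq:fibres}, it is bijective modulo $\varpi^n$ for all $n$. So its target is the $\varpi$-adic completion of its source. The source has torsion-free terms, and its cohomology is finitely generated by Theorem \ref{thm:finite generation}. It is therefore derived $\varpi$-complete, and the map is a quasi-isomorphism. Tensoring with $C$ proves the theorem in this case.

A simple $K_0\times\Gbb$-module has the form $U\boxtimes V'$. The pro-$p$ kernel of $K_0\to G(k)$ acts trivially on $U$. By Steinberg's restriction theorem \cite{Ste63}, $U$ extends to $G_C$, and hence to the factor $G[[t]]$ of $P_C$. The action on $V'$ factors through a finite product of groups $G[[t-x]]$, with nonzero points $x$ in distinct orbits. So $U\boxtimes V'$ is the restriction of a $P_C$-module. By the five lemma, the theorem holds for $K_0$ and all $V$.

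Let $K'\subset K$ be open, and let $V'$ be a $K'\times\Gbb$-module. The module induced from $V'$ to $K\times\Gbb$ pulls back under $\delta$ to the representation induced from $K'$ to $K$. By Shapiro's lemma on both sides, the theorem for this induced module is equivalent to the theorem for $V'$. Hence the theorem for $K$ implies the theorem for $K'$. The converse holds too, because every $K\times\Gbb$-module has a right resolution by such induced modules. We conclude by passing from $K_0$ to $K_0\cap K$ and then to $K$.
\end{proof}

\subsection{Representations}

\begin{lemma}\label{lem:density}
The subgroup $\delta(K)$ is Zariski dense in the reduced group scheme $K\times\Gbb$.
\end{lemma}
\begin{proof}
Perfection is a homeomorphism. So it suffices to show that every open subgroup of $K$ has dense image in $\prod_{x\in S}G\{t^n\}_C$ under $(\tau_x)_x$, for all finite $S\subset\Xi$ and all $n$. This group is generated by its root subgroups. It is therefore enough to prove that $t^{r_0}k[t]$ has dense image in the vector group $\prod_{x\in S}C[t]/(t^n)$, for every $r_0$.

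If not, a nonzero additive polynomial vanishes on the image. Evaluating it at $ct^r$ gives a relation
\[
\sum_{x,m,j}b_{x,m,j}\,c^{p^j}\binom rm (x^{p^j})^{r-m}=0\qquad(c\in k,\ r\geq r_0).
\]
By the independence of the automorphisms of $k$, we may assume that the $j$ which occur are all congruent modulo $[k:\Fbb_p]$. Then the elements $y=x^{p^j}$ are nonzero and pairwise distinct, by the choice of $\Xi$. The functions $r\mapsto\binom rm y^{r-m}$ on $r\geq r_0$ are linearly independent, because $t^{r_0}C[t]\to\prod_yC[t]/(t-y)^n$ is surjective. This is a contradiction.
\end{proof}

We need the following part of Pink's theorem.

\begin{theorem}[{\cite[Theorem 0.2]{Pin98}}]\label{thm:Pink}
For $j=1,2$, let $G_j$ be an absolutely simple adjoint group over a non-archimedean local field $F_j$. Let $\Gamma\subset G_1(F_1)\times G_2(F_2)$ be a compact subgroup whose two projections are Zariski dense. Then there exist
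\begin{itemize}
\item a closed semisimple subring $D\subset F_1\times F_2$ over which $F_1\times F_2$ is finite,
\item a fibrewise absolutely almost simple, simply connected group $\tilde H$ over $D$, and
\item isogenies $\tilde H\times_DF_j\to G_j$ for $j=1,2$,
\end{itemize}
such that the closure of $[\Gamma,\Gamma]$ is the image of an open subgroup of $\tilde H(D)$.
\end{theorem}

\begin{lemma}\label{lem:irreducible}
Let $\rho\colon K\to GL(V)$ be an irreducible continuous representation over $C$. On some open subgroup of $K$, it is the restriction of a representation of $\Gbb$.
\end{lemma}
\begin{proof}
For every $n\geq 1$, the groups $u_\alpha(t^nk[[t]])$ generate an open subgroup of $G(F)$, as a computation in $SL_2$ shows. Hence the elements of order $p$ in an open subgroup generate an open subgroup. Commutators with $T$ show that the commutator subgroup of an open subgroup is open as well.

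Replace $K$ by an open normal subgroup such that the Zariski closure $H$ of $\rho(K)$ is connected. The representation stays semisimple, so $H$ is reductive. A character of $H$ kills the images of the elements of order $p$, so it is trivial. Thus $H$ is semisimple. Enlarge $E$ so that $H$ is defined and split over $E$. Let $H_1,\dots,H_m$ be the simple factors of its adjoint group, and let $\rho_i\colon K\to H_i(E)$ be the induced maps.

Fix $i$, and apply Theorem \ref{thm:Pink} to the image $\Gamma$ of $K$ in $G^{\mathrm{ad}}(F)\times H_i(E)$. If $D$ were not a field, then $\Gamma$ would contain an infinite subgroup of $1\times H_i(E)$. This is impossible, because $K\to G^{\mathrm{ad}}(F)$ has finite kernel. So $D$ is a field. Extend $D\to E$ to an embedding $\iota_i\colon F\to C$. It is continuous, since $F/D$ is finite.

After base change to $C$, the two isogenies lift to homomorphisms $\tilde H_C\to G_C$ and $\tilde H_C\to H_C$. The image of the second is the almost simple factor above $H_i$. The first has infinitesimal kernel, because $G$ is simply connected, so it is an isomorphism on perfections. We obtain a homomorphism $\psi_i\colon G_C^{\perf}\to H_C$. For $\gamma\in[K,K]$, the element $\psi_i(\iota_i\gamma)$ has image $\rho_i(\gamma)$ in $H_i(C)$, and trivial image in the other adjoint factors.

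Every continuous embedding $F\to C$ has the form $a\mapsto a(x)^{p^j}$, with $x\in\Xi$ and $j\in\Zbb$. Hence $\gamma\mapsto\prod_i\psi_i(\iota_i\gamma)$ is the restriction of a homomorphism $\Gbb\to H_C$. On the open subgroup $[K,K]$, it agrees with $\rho$ modulo the finite centre of $H(C)$. By continuity, it agrees with $\rho$ on an open subgroup.
\end{proof}

\begin{theorem}\label{thm:representations}
The functor $\delta^*$ is an equivalence from $K\times\Gbb$-modules to continuous representations of $K$ over $C$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:density}, the functor is fully faithful, and its essential image is closed under subobjects. By Theorem \ref{thm:comparison} with $i=1$, applied to $\Hom_C(V,V')$, the image is closed under extensions. It remains to show that it contains every irreducible representation $V$. By Lemma \ref{lem:irreducible}, the restriction of $V$ to some open subgroup $K'$ comes from a $\Gbb$-module $V'$. Then $V$ embeds in the induced representation $C[K/K']\otimes V'$, which lies in the image.
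\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorem \ref{thm:main} and the equality $\varinjlim_{K'}\Ocal(K'\times\Gbb)=\Ocal(\Gbb)$. Part (2) follows from Theorem \ref{thm:comparison} and the K\"unneth formula. The factors of $\Gbb$ at points other than the $x_j$ do not contribute, since $H^i(J_C^{\perf},C)=\varinjlim_{\Fr}H^i(J_C,C)=0$ for $i>0$ by Corollary \ref{cor:vanishing}. For (3), note that $G^{\perf}$ is a retract of $J^{\perf}$. Moreover, the centre of $G(C)$ is central in $J^{\perf}_C$, so it acts trivially on cohomology.
\end{proof}

\end{document}
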